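\documentclass[11pt]{amsart}

\usepackage[margin=1.20in]{geometry}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\sym}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\lcm}{lcm}

\title[The McCallum--Sharifi Conjecture]
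{The McCallum--Sharifi Conjecture without Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We carry the pole-exchange calculus for root averages over to Milnor
\(K\)-theory and use it to prove the conjecture of McCallum and Sharifi on
cup products of cyclotomic units. For every odd prime \(p\) and every
\(r\geq1\), we show that the Steinberg symbols of cyclotomic units generate
the plus part of \(K_2(\ZZ[\mu_{p^r}])\otimes\ZZ_p\). Neither Vandiver's
conjecture nor any hypothesis on \(p\)-adic \(L\)-functions is assumed.
Pole exchange rewrites the transfer of a cyclotomic symbol from an auxiliary
level as a sum of symbols of the original level. A weighted sum of these
transfers is then identified with an explicit combination of ideal classes.
At a general level \(N\) with \(p\nmid\varphi(N)\), the same argument decides
which even eigenspaces are generated by cyclotomic symbols, under a local
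condition on the character.
\end{abstract}

\maketitle

\section{Introduction}

Let \(p\) be an odd prime, and let \(A\) be the \(p\)-part of the class group
of \(\QQ(\mu_p)\). Write \(\mathcal G\) for the Galois group of the maximal
extension of \(\QQ(\mu_p)\) unramified outside \(p\). Cup product of Kummer
classes defines a pairing
\begin{equation}\label{eq:pairing}
 \ZZ[\mu_p,1/p]^*\times\ZZ[\mu_p,1/p]^*
 \longrightarrow H^2(\mathcal G,\mu_p^{\otimes2})\cong\mu_p\otimes A .
\end{equation}
The target is isomorphic to \(K_2(\ZZ[\mu_p])/p\), and under this isomorphism
the pairing is the Steinberg symbol, up to sign \cite{Tate,MS}. Superscripts
\(\pm\) will denote the eigenspaces of complex conjugation. Vandiver's
conjecture is the assertion \(A^+=0\).

McCallum and Sharifi \cite{MS} conjectured that the values of
\eqref{eq:pairing} generate the target for every \(p\) satisfying Vandiver's
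conjecture. Without that assumption, the expected statement is that the
symbols of cyclotomic \(p\)-units generate the plus part
\(\mu_p\otimes A^-\) \cite{Sharifi2011}. All values of the pairing are
locally trivial, so no Hilbert symbol detects them, and it is difficult to
show that even one of them is nonzero.

The conjecture was proved for \(p=37\) in \cite{MS}. Sharifi
\cite{Sharifi2007} proved it for \(p<1000\) by relating the pairing to the
Eisenstein ideal. Busuioc \cite{Busuioc} and Sharifi \cite{Sharifi2011} then
introduced a map \(\varpi\) from Manin symbols to cyclotomic symbols. Sharifi
conjectured that, modulo the Eisenstein ideal, \(\varpi\) is inverse to a map
\(\Upsilon\) defined by the Galois action on the cohomology of modular curves.

The strongest general result in this direction is due to Fukaya and Kato
\cite{FK}. They establish the expected identity after multiplication by the
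derivative of a \(p\)-adic \(L\)-function. Further results on \(\Upsilon\) and
\(\varpi\) appear in \cite{WWE,Ohta,SV}. Surjectivity follows from this theory
under additional hypotheses, notably that the \(p\)-adic \(L\)-function has no
multiple zeros. Such hypotheses can be tested for a given prime. We know of no
earlier proof for all primes, even assuming Vandiver's conjecture.

Our method comes from lattice-point counting. Xin and Zhang \cite{XZ}, building
on \cite{Xin2015}, evaluate averages of rational functions over the roots of a
binomial \(1-u\lambda^s\). They reduce exponents modulo the binomial and
exchange its poles for those of the other factors, until only unimodular terms
are left. No root is computed and no cone is subdivided. These two operations
require little more than a trace and a residue theorem, and Milnor
\(K\)-theory has both. In that setting the unimodular terms are symbols of
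cyclotomic units.

The proof has three steps.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Let \(\ell\equiv1\pmod p\) be a prime and let
\(\alpha,\beta\in\mu_p\setminus\{1\}\). Pole exchange expresses the transfer of
\(\{1-\alpha\zeta_\ell,1-\beta\zeta_\ell^c\}\) to \(\QQ(\mu_p)\) through symbols
of cyclotomic units of \(\QQ(\mu_p)\). This step has close relatives in
\(K\)-theory, which are credited in Remark~\ref{rem:credit}.

\item We weight these transfers by the discrete logarithm of \(c\) and sum.
Modulo \(p\), the result is an explicit combination of the classes of the
primes above \(\ell\). The use of Hilbert's Theorem~90 here is taken from
Thaine \cite{Thaine}, and the weights form Kolyvagin's derivative operator
\cite{Kolyvagin}. We apply these devices inside a \(K_2\)-transfer.

\item Chebotarev's theorem shows that these combinations fill an eigenspace as
soon as two suitable cyclotomic units are not \(p\)th powers. A classical
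bound on the index of irregularity always supplies such a pair.
\end{enumerate}

For every odd prime \(p\) and every \(r\geq1\), Theorem~\ref{thm:main} states
that the Steinberg symbols of the cyclotomic units of \(\QQ(\mu_{p^r})\)
generate
\[
 \bigl(K_2(\ZZ[\mu_{p^r}])\otimes\ZZ_p\bigr)^+ .
\]
The case \(r=1\) contains both forms of the conjecture. It also shows that
\(\varpi\) is surjective on \(H_1(X_1(p),\ZZ_p)\), and that
\(K_{2k-2}(\ZZ)\otimes\ZZ_p\) is generated by products of odd \(K\)-groups for
every even \(k\geq p+3\). Theorem~\ref{thm:general} treats a general level
\(N\) with \(p\nmid\varphi(N)\), including the case \(p\nmid N\).

Section~\ref{sec:symbols} collects the facts about \(K_2\) that we use.
Section~\ref{sec:exchange} develops pole exchange for transfers, and
Section~\ref{sec:weighted} evaluates the weighted sum.
Section~\ref{sec:general} compares the two computations at a general level.
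Section~\ref{sec:main} proves the conjecture and its consequences, and
Section~\ref{sec:conclusion} records what remains open.

\section{Cyclotomic symbols and the class group}\label{sec:symbols}

We first fix notation and recall the standard properties of transfers. We
then describe how ideal classes give elements of \(K_2\).

\subsection{Notation and transfers}

Let \(N\geq3\), let \(p\) be an odd prime, and put
\[
 M:=\lcm(N,p),\qquad F:=\QQ(\mu_M),\qquad
 \cO:=\ZZ[\mu_M,1/M],\qquad \Delta:=\Gal(F/\QQ).
\]
The action of \(\Delta\) on \(\mu_p\) is denoted by \(\omega\). We write
\(K\)-groups additively, and \(\Nm_{L/F}\) denotes both the norm and the
transfer. For a finite place \(v\) with residue field \(k_v\), the tame symbol
\(\partial_v:K_2(F)\to k_v^*\) is normalized by
\[
 \partial_v\{x,b\}=\overline x^{\,v(b)}\qquad\text{when }v(x)=0 .
\]
The following facts can be found in \cite{BassTate} and
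\cite[Chapter~7]{GS}. Here \(L/F\) is a finite extension.
\begin{enumerate}[label=\textup{(K\arabic*)},leftmargin=*]
\item For \(x\in L^*\) and \(a\in F^*\), one has
\(\Nm_{L/F}\{x,a\}=\{\Nm_{L/F}x,a\}\).
\item For \(z\in K_2(L)\), one has
\(\partial_v(\Nm_{L/F}z)=\prod_{w\mid v}\Nm_{k_w/k_v}(\partial_wz)\).
\item For \(\xi\) in the Milnor group \(K_3^{\mathrm{Mil}}(F(\lambda))\), one has
\(\sum_P\Nm_{F(P)/F}(\partial_P\xi)=0\), where \(P\) runs over the closed points
of \(\mathbb P^1_F\). The residue \(\partial_P\) kills symbols of three units
at \(P\). It sends \(\{a,b,\pi\}\) to \(\{a(P),b(P)\}\) when \(a,b\) are units
and \(\pi\) is a uniformizer.
\end{enumerate}

For \(z\in K_2(F)\), let \(z^+:=(z+\overline z)/2\) in
\(K_2(F)\otimes\ZZ[1/2]\), where the bar is complex conjugation. For
\(\alpha,\beta\in\mu_N\setminus\{1\}\), set
\[
 \sym\alpha\beta:=\{1-\alpha,1-\beta\}^+ .
\]

\begin{lemma}\label{lem:roots}
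Let \(\varepsilon,\varepsilon'\) be roots of unity in \(F\). Then
\(2\{\varepsilon,\varepsilon'\}=0\) and \(\{\varepsilon,1-\alpha\}^+=0\).
Consequently,
\[
 \sym{\alpha^{-1}}\beta=\sym\alpha\beta=-\sym\beta\alpha .
\]
\end{lemma}

\begin{proof}
If \(\xi\) generates the roots of unity of \(F\), then
\(\{\varepsilon,\varepsilon'\}\) is a multiple of \(\{\xi,\xi\}=\{\xi,-1\}\).
Since \(1-\alpha^{-1}=-\alpha^{-1}(1-\alpha)\), conjugation sends
\(\{\varepsilon,1-\alpha\}\) to its negative, up to \(2\)-torsion. The same
identity and antisymmetry give the last assertion.
\end{proof}

\begin{definition}[Closed sum]
A \emph{closed sum} is an element
\[
 \sum_{i=0}^{n-1}\sym{u_i}{u_{i+1}},
 \qquad u_i\in\mu_N\setminus\{1\},\quad u_n=u_0 .
\]
\end{definition}

By bilinearity and telescoping, a closed sum can also be written as
\begin{equation}\label{eq:closed-units}
 \sum_{i=0}^{n-1}
 \left\{\frac{1-u_i}{1-u_0},\frac{1-u_{i+1}}{1-u_0}\right\}^+ .
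\end{equation}
When \(N\) is prime, all entries in \eqref{eq:closed-units} are cyclotomic
units.

\subsection{Tate's exact sequence}

The group \(K_2(\cO)\) is finite, and there is an exact sequence
\[
 0\longrightarrow K_2(\cO)\longrightarrow K_2(F)
 \xrightarrow{\ (\partial_v)\ }\bigoplus_{v\nmid M}k_v^*\longrightarrow0 ;
\]
see \cite{Weibel}. In particular, \(K_2(\cO)\) contains the symbols of
elements of \(\cO^*\).

For \(v\nmid M\), identify \(\mu_p\) with its image in \(k_v^*\). Given a
finitely supported family \(\zeta_v\in\mu_p\), choose \(z\in K_2(F)\) with
\(\partial_vz=\zeta_v\) for all \(v\nmid M\). Then \(pz\in K_2(\cO)\), and we
put
\begin{equation}\label{eq:delta}
 \delta\Bigl(\sum_v\zeta_v\otimes[v]\Bigr):=pz\bmod pK_2(\cO).
\end{equation}

\begin{proposition}[{\cite[Theorem~6.2]{Tate}}]\label{prop:tate}
The rule \eqref{eq:delta} and the Hilbert symbols give an exact sequence of
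\(\Delta\)-modules
\[
 0\longrightarrow\mu_p\otimes\Cl(\cO)
 \xrightarrow{\ \delta\ }K_2(\cO)/p
 \longrightarrow\bigoplus_{v\mid M}\mu_p
 \longrightarrow\mu_p\longrightarrow0 .
\]
\end{proposition}

If \(M\) is a power of \(p\), then only one prime divides \(M\), and it is
principal. In that case \(\delta\) is an isomorphism and \(\Cl(\cO)\) is the
class group of \(F\).

\section{Root transfers and pole exchange}\label{sec:exchange}

We now replace the root average of \cite{XZ} by a transfer. We keep the letter
\(\Phi\), but do not divide by the number of roots.

\begin{definition}[Root transfer]
For \(u\in F^*\) and \(s\geq1\), the algebra \(F[\lambda]/(1-u\lambda^s)\) is a
product of fields \(L_j\). If \(a,b\) are units of this algebra, with
components \(a_j,b_j\), set
\[
 \Phi_{u,s}^{\lambda}\{a,b\}:=\sum_j\Nm_{L_j/F}\{a_j,b_j\}\in K_2(F).
\]
\end{definition}

Let \(u,y\in\mu_N\), \(s\geq1\), and \(c\in\ZZ\). We call \((u,s;y,c)\) a
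\emph{state} if
\begin{equation}\label{eq:state}
 \gcd(s,c)=1,\qquad u\neq1,\qquad w:=u^cy^{-s}\neq1 .
\end{equation}
We call \(s\) its \emph{order} and \(w\) its \emph{endpoint}. A common root of
\(1-u\lambda^s\) and \(1-y\lambda^c\) would force \(w=1\), and \(\lambda=1\) is
not a root of \(1-u\lambda^s\). Hence every state has a well-defined value
\[
 R(u,s;y,c):=
 \bigl(\Phi_{u,s}^{\lambda}\{1-\lambda,\,1-y\lambda^c\}\bigr)^+ .
\]

\begin{proposition}[Remainder reduction and inversion]\label{prop:reduction}
Let \((u,s;y,c)\) be a state with endpoint \(w\), and let \(q\in\ZZ\). Then
\((u,s;yu^{-q},c-qs)\) and \((u,s;y^{-1},-c)\) are states with endpoints \(w\)
and \(w^{-1}\), respectively, and
\[
 R(u,s;y,c)=R(u,s;yu^{-q},c-qs)=R(u,s;y^{-1},-c).
\]
\end{proposition}

\begin{proof}
The endpoints are read off from \eqref{eq:state}. The first equality holds
because \(u\lambda^s=1\) in the algebra. For the second, write
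\[
 1-y\lambda^c=-y\lambda^c(1-y^{-1}\lambda^{-c}).
\]
We have \(\{1-\lambda,\lambda\}=0\), and the norm of \(1-\lambda\) is
\(1-u^{-1}\). By (K1), the two values differ by \(\{1-u^{-1},-y\}^+\). This is
zero by Lemma~\ref{lem:roots}.
\end{proof}

\begin{proposition}[Pole exchange]\label{prop:exchange}
Let \((u,s;y,c)\) be a state with endpoint \(w\), and suppose that \(c\geq1\)
and \(y\neq1\). Then \((y,c;u,s)\) is a state with endpoint \(w^{-1}\), and
\[
 R(u,s;y,c)=\sym uy+R(y,c;u,s).
\]
\end{proposition}

\begin{proof}
The first assertion is immediate. Apply (K3) to
\[
 \xi=\{1-\lambda,\ 1-y\lambda^c,\ 1-u\lambda^s\}.
\]
The three entries have simple zeros and are pairwise coprime. After taking
plus parts, the zeros of the third entry contribute \(R(u,s;y,c)\). Those of
the second entry contribute \(-R(y,c;u,s)\). The point \(\lambda=1\)
contributes \(\sym yu=-\sym uy\). All other finite points contribute zero.

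At infinity, each entry is a power of \(\pi=1/\lambda\) times a unit whose
value is a root of unity. Since \(\{\pi,\pi\}=\{\pi,-1\}\), the residue there
is a sum of symbols of roots of unity. Its plus part vanishes by
Lemma~\ref{lem:roots}.
\end{proof}

\begin{theorem}[Reduction to the base level]\label{thm:chain}
For every state \((u,s;y,c)\) with endpoint \(w\), there are
\(u_0,\ldots,u_n\in\mu_N\setminus\{1\}\) with \(u_0=u\) and \(u_n=w\) such that
\[
 R(u,s;y,c)=\sum_{i=0}^{n-1}\sym{u_i}{u_{i+1}} .
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:roots}, it is enough to reach \(u_n=w^{\pm1}\). We use
induction on the order. If \(s=1\), then \(\lambda=u^{-1}\), and the value is
\(\sym{u^{-1}}{w^{-1}}=\sym uw\).

Let \(s>1\). Since \(s\nmid c\), two consecutive integers \(q\) satisfy
\(0<|c-qs|<s\). The two corresponding coefficients \(yu^{-q}\) differ by the
factor \(u\neq1\), so at least one of them is not \(1\). Reduce with this
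\(q\), and invert if the remainder is negative. By
Proposition~\ref{prop:reduction}, we may therefore assume that
\[
 1\leq c<s,\qquad y\neq1 .
\]
Proposition~\ref{prop:exchange} now gives \(\sym uy\) plus the value of the
state \((y,c;u,s)\), which has smaller order. By induction, that value is a
chain from \(y\) to \(w^{\pm1}\).
\end{proof}

For example, if \(N=13\) and \(\xi\) is a primitive \(13\)th root of unity,
the orders \(7,3,1\) give
\[
 R(\xi,7;\xi^5,3)=\sym\xi{\xi^5}+\sym{\xi^5}{\xi^4}+\sym{\xi^4}{\xi^7}.
\]

\begin{corollary}\label{cor:closed}
Let \(\ell\equiv1\pmod M\) be a prime, let \(\zeta_\ell\) be a primitive
\(\ell\)th root of unity, and put \(L=F(\zeta_\ell)\). For
\(\alpha,\beta\in\mu_N\setminus\{1\}\) and \(\ell\nmid c\), the element
\[
 \bigl(\Nm_{L/F}\{1-\alpha\zeta_\ell,\,1-\beta\zeta_\ell^c\}\bigr)^+
\]
is a closed sum.
\end{corollary}

\begin{proof}
Since \(\alpha^\ell=\alpha\) and \(\beta^\ell=\beta\), the quadruple
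\((\alpha^{-1},\ell;\beta\alpha^{-c},c)\) is a state with endpoint
\(\beta^{-1}\). Its algebra is \(F\times L\), with
\(\lambda=(\alpha,\alpha\zeta_\ell)\). Its value is therefore
\(\sym\alpha\beta\) plus the displayed element. By Theorem~\ref{thm:chain},
this value is a chain from \(\alpha^{-1}\) to \(\beta^{-1}\). Adding
\(-\sym\alpha\beta=\sym{\beta^{-1}}{\alpha^{-1}}\) closes the chain.
\end{proof}

\begin{remark}\label{rem:credit}
Rosset and Tate \cite{RT} compute \(K_2\)-transfers by reciprocity and the
Euclidean algorithm for polynomials. What we take from \cite{Xin2015,XZ} is a
recursion that never leaves the class of binomials. Chains of symbols attached
to continued fractions also define the Eisenstein cocycle of Sharifi and
Venkatesh \cite{SV}, who likewise choose chains that avoid vanishing entries.
Theorem~\ref{thm:chain} can be viewed as a transfer form of their
construction. A related use of Milnor \(K\)-theory for unimodular reduction
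appears in \cite{CRR}.
\end{remark}

\section{The weighted transfer}\label{sec:weighted}

We next evaluate a combination of the same transfers in a second way, without
using pole exchange.

Keep \(\ell\) and \(L\) as in Corollary~\ref{cor:closed}. Fix a primitive root
\(g\) modulo \(\ell\), and let \(\sigma\) be the generator of \(\Gal(L/F)\)
with \(\sigma\zeta_\ell=\zeta_\ell^g\). The prime \(\ell\) splits completely in
\(F\). For a prime \(\mathfrak l\mid\ell\) of \(F\), define
\(\ind_{\mathfrak l}:\cO^*\to\ZZ/(\ell-1)\) and a generator
\(\zeta_{\mathfrak l}\) of \(\mu_p\) by
\[
 a\equiv g^{\ind_{\mathfrak l}(a)},\qquad
 \zeta_{\mathfrak l}\equiv g^{(\ell-1)/p}\pmod{\mathfrak l}.
\]
Put
\(e_{\mathfrak l}:=\delta(\zeta_{\mathfrak l}\otimes[\mathfrak l])
\in K_2(\cO)/p\). For \(\tau\in\Delta\), these definitions give
\begin{equation}\label{eq:equivariance}
 \ind_{\tau\mathfrak l}(a)=\ind_{\mathfrak l}(\tau^{-1}a),
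 \qquad e_{\tau\mathfrak l}=\tau e_{\mathfrak l}.
\end{equation}
For \(\alpha,\beta\in\mu_N\setminus\{1\}\), define the \emph{weighted transfer}
\[
 \Theta_\ell(\alpha,\beta):=\sum_{t=0}^{\ell-2}t\,
 \Nm_{L/F}\bigl\{1-\alpha\zeta_\ell,\,1-\beta\zeta_\ell^{g^t}\bigr\}.
\]

\begin{theorem}[Class formula]\label{thm:formula}
The element \(\Theta_\ell(\alpha,\beta)\) lies in \(K_2(\cO)\), and its image
in \(K_2(\cO)/p\) is
\[
 \sum_{\mathfrak l\mid\ell}
 \ind_{\mathfrak l}(1-\alpha)\,\ind_{\mathfrak l}(1-\beta)\,e_{\mathfrak l}.
\]
\end{theorem}

\begin{proof}
Write \(\Nm=\Nm_{L/F}\), \(x=1-\alpha\zeta_\ell\), and
\(y=1-\beta\zeta_\ell\). Then
\[
 \Nm x=\frac{1-\alpha^\ell}{1-\alpha}=1,
\]
and likewise \(\Nm y=1\). In particular, the algebraic integers \(x\) and
\(y\) are units. By Hilbert's Theorem~90, there is \(b\in L^*\) with
\(y=\sigma(b)/b\).

Put \(D=\sum_{t=0}^{\ell-2}t\sigma^t\). The identity
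\((\sigma-1)D=(\ell-1)-\sum_{t=0}^{\ell-2}\sigma^t\) gives
\(y^D=b^{\ell-1}/\Nm b\). By (K1),
\[
 \Theta_\ell(\alpha,\beta)=\Nm\{x,y^D\}
 =(\ell-1)\Nm\{x,b\}-\{\Nm x,\Nm b\}
 =(\ell-1)\Nm\{x,b\}.
\]
Thus
\begin{equation}\label{eq:pz}
 \Theta_\ell(\alpha,\beta)=pz,\qquad
 z:=\frac{\ell-1}p\,\Nm\{x,b\}\in K_2(F).
\end{equation}
It remains to compute the tame symbols of \(z\).

Suppose first that \(v\nmid\ell\). Since \(\sigma(b)/b\) is a unit, \(b\) has
the same valuation \(m\) at every place \(w\mid v\). As \(v\) is unramified in
\(L\), (K2) gives
\[
 \partial_v\Nm\{x,b\}
 =\prod_{w\mid v}\Nm_{k_w/k_v}(\overline x)^m
 =\overline{\Nm x}^{\,m}=1 .
\]

Now let \(\mathfrak l\mid\ell\). This prime is totally ramified in \(L\). The
prime \(\mathfrak L\) above it has residue field \(\FF_\ell\) and uniformizer
\(\pi=1-\zeta_\ell\). Let \(m\) be the valuation of \(b\) at \(\mathfrak L\).
The automorphism \(\sigma\) acts trivially on the residue field, and
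\(\sigma(\pi)/\pi\equiv g\). Hence
\[
 1-\beta\equiv y=\frac{\sigma(b)}b\equiv g^m\pmod{\mathfrak L},
\]
so \(m\equiv\ind_{\mathfrak l}(1-\beta)\pmod{\ell-1}\). Also
\(x\equiv1-\alpha\pmod{\mathfrak L}\). By (K2),
\[
 \partial_{\mathfrak l}z=\overline{(1-\alpha)}^{\,m(\ell-1)/p}
 =\zeta_{\mathfrak l}^{\,\ind_{\mathfrak l}(1-\alpha)
                        \ind_{\mathfrak l}(1-\beta)} .
\]
Both assertions now follow from \eqref{eq:pz} and \eqref{eq:delta}.
\end{proof}

\section{Generation at a general level}\label{sec:general}

In this section we assume that \(p\nmid\varphi(N)\). Then \(|\Delta|\) is
prime to \(p\), and
\[
 Y:=K_2(\cO)\otimes\Fb
\]
is the direct sum of its eigenspaces \(Y^\chi\) for the characters
\(\chi:\Delta\to\Fb^{\,*}\). Let
\[
 \cC\subseteq\cO^*\otimes\Fb\subseteq F^*\otimes\Fb
\]
be the span of the elements \(1-\alpha\) with
\(\alpha\in\mu_N\setminus\{1\}\). The second inclusion holds because a \(p\)th
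root in \(F\) of an element of \(\cO^*\) lies in \(\cO^*\).

\begin{definition}
A character \(\chi\) is \emph{good} if it is even and \(\cC^\chi\neq0\).
\end{definition}

\begin{theorem}[Generation criterion]\label{thm:general}
Let \(\chi\) be an even character of \(\Delta\). Suppose that
\(\chi\omega^{-1}\) is nontrivial on the decomposition group of each prime
dividing \(M\).
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If \(\chi\) is a product of two good characters, then \(Y^\chi\) is
contained in the span of the closed sums.
\item Otherwise, every \(\sym\alpha\beta\) has zero component in \(Y^\chi\).
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let \(Z\subseteq Y\) be the span of the closed sums. It is stable under
\(\Delta\). If it does not contain \(Y^\chi\), there is a nonzero linear form
\(\psi:Y\to\Fb\) such that
\[
 \psi(Z)=0,\qquad \psi\circ\tau=\chi(\tau)\psi\quad(\tau\in\Delta).
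\]
Since \(\chi\) is even, \(\psi(z)=\psi(z^+)\) for all \(z\).

Let \(\ell\equiv1\pmod M\) be any prime. By Corollary~\ref{cor:closed},
\(\psi\) kills every \(\Theta_\ell(\alpha,\beta)\). Theorem~\ref{thm:formula}
and bilinearity then give
\[
 \sum_{\mathfrak l\mid\ell}
 \ind_{\mathfrak l}(\eta_1)\ind_{\mathfrak l}(\eta_2)\,\psi(e_{\mathfrak l})=0
 \qquad(\eta_1,\eta_2\in\cC),
\]
where \(\ind_{\mathfrak l}\) is reduced modulo \(p\) and extended linearly.
Write \(\chi=\chi_1\chi_2\) with \(\chi_1,\chi_2\) good, and fix
\(0\neq\eta_i\in\cC^{\chi_i}\). By \eqref{eq:equivariance}, replacing
\(\mathfrak l\) by \(\tau\mathfrak l\) multiplies a summand by
\[
 \chi_1(\tau)^{-1}\chi_2(\tau)^{-1}\chi(\tau)=1 .
\]
All \(|\Delta|\) summands are therefore equal, and
\begin{equation}\label{eq:triple}
 \ind_{\mathfrak l}(\eta_1)\ind_{\mathfrak l}(\eta_2)\,\psi(e_{\mathfrak l})=0
\end{equation}
for every prime \(\mathfrak l\nmid M\) of \(F\) of degree one.

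We now find a prime that violates \eqref{eq:triple}. Fix a generator \(\zeta\)
of \(\mu_p\). By Kummer theory, \(\eta_1\) and \(\eta_2\) define nonzero
continuous homomorphisms
\[
 f_1,f_2:\Gal(\overline F/F)\longrightarrow\Fb
\]
such that \(f_i(\operatorname{Frob}_{\mathfrak l})\) is a nonzero scalar times
\(\ind_{\mathfrak l}(\eta_i)\).

The module \(\bigoplus_{v\mid M}\mu_p\) is a sum of modules induced from
\(\omega\) on decomposition groups. By hypothesis, \(\chi\) does not occur in
it. Proposition~\ref{prop:tate} thus shows that \(Y^\chi\) lies in the span of
the image of \(\delta\). Hence
\(\mathfrak a\mapsto\psi(\delta(\zeta\otimes[\mathfrak a]))\) is a nonzero
homomorphism on \(\Cl(\cO)\). By class field theory, it defines a third
nonzero homomorphism \(f_3\), and \(f_3(\operatorname{Frob}_{\mathfrak l})\) is
a nonzero scalar times \(\psi(e_{\mathfrak l})\).

The maps \(f_1,f_2,f_3\) factor through one finite abelian group. Their
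kernels have index at least \(p\geq3\) and share the identity, so they do not
cover this group. By Chebotarev's theorem, some prime \(\mathfrak l\nmid M\) of
degree one has its Frobenius outside all three kernels. This contradicts
\eqref{eq:triple}.

(ii) The symbol induces an equivariant bilinear map
\(\cC\times\cC\to Y\). The minus part of \(1-\alpha\) lies in the span of the
roots of unity. By Lemma~\ref{lem:roots}, \(\sym\alpha\beta\) is therefore the
symbol of the plus parts of \(1-\alpha\) and \(1-\beta\). These are sums of
eigenvectors with good characters, which proves the assertion.
\end{proof}

\begin{corollary}\label{cor:general}
Suppose that \(p\) divides neither \(\varphi(N)\) nor the class number of
\(\QQ(\mu_N)^+\). Then the span of the closed sums contains \(Y^\chi\) for
every even character \(\chi\) modulo \(N\) that satisfies the local hypothesis
of Theorem~\ref{thm:general}.
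\end{corollary}

\begin{proof}
Since \(p\nmid|\Delta|\), an element of a subfield of \(F\) that is not a
\(p\)th power does not become one in \(F\). A prime \(q\mid N\) equals
\(\prod_{1\neq\alpha\in\mu_q}(1-\alpha)\), so the trivial character is good.
By Sinnott \cite{Sinnott}, the index of the cyclotomic units in the unit group
of \(\QQ(\mu_N)^+\) is its class number times a power of \(2\). Thus \(\cC\)
contains the image of that unit group. By Dirichlet's unit theorem, every
nontrivial even character modulo \(N\) occurs in this image. Hence \(\chi\) is
good, and we may write \(\chi=\chi\cdot1\).
\end{proof}

\section{Prime-power level}\label{sec:main}

For \(N=p\), the criterion can be verified with no assumption on class
numbers. The estimate needed goes back to Carlitz \cite{Carlitz} and
Mets\"ankyl\"a \cite{Metsankyla}; we include the short argument.

\begin{lemma}\label{lem:half}
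If \(N=p\), then more than half of the \((p-1)/2\) even characters are good.
Hence every even character is a product of two good characters.
\end{lemma}

\begin{proof}
The trivial character is good, because \(p\) is not a \(p\)th power in \(F\).
This settles \(p=3\), so let \(p\geq5\). For even \(i\) with
\(2\leq i\leq p-3\), if the cyclotomic unit in the \(\omega^i\)-eigenspace is a
\(p\)th power, then \(p\) divides the Bernoulli number \(B_i\)
\cite[Theorem~8.16]{Washington}. The number of even characters that are not
good is therefore at most the number \(i(p)\) of such \(i\) with
\(p\mid B_i\).

The relative class number is
\[
 h^-=2p\prod_{\theta\text{ odd}}\Bigl(-\frac12B_{1,\theta}\Bigr),
 \qquad
 B_{1,\theta}=\sum_{a=1}^{p-1}\theta(a)\Bigl(\frac ap-\frac12\Bigr),
\]
where \(\theta\) runs over the odd Dirichlet characters modulo \(p\). Regard
\(\omega\) as the Teichm\"uller character. Then \(pB_{1,\omega^{-1}}\) is a
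\(p\)-adic unit, and \(B_{1,\omega^{i-1}}\equiv B_i/i\pmod p\) for \(i\) as
above \cite[Chapters~4 and~5]{Washington}. Hence \(p^{i(p)}\mid h^-\).

On the other hand, orthogonality of characters gives
\[
 \frac2{p-1}\sum_{\theta\text{ odd}}|B_{1,\theta}|^2
 =2\sum_{a=1}^{p-1}\Bigl(\frac ap-\frac12\Bigr)^2
 =\frac{(p-1)(p-2)}{6p}<\frac p6 .
\]
By the inequality of arithmetic and geometric means,
\[
 p^{i(p)}\leq h^-<2p\Bigl(\frac p{24}\Bigr)^{(p-1)/4}<p^{(p-1)/4},
\]
where the last step uses \(2p<24^{(p-1)/4}\) for \(p\geq5\). Thus
\(i(p)<(p-1)/4\), which proves the first assertion.

If \(G\) is the set of good characters and \(\chi\) is even, then \(G\) and
\(\chi G^{-1}\) each contain more than half of the even characters. They
therefore intersect.
\end{proof}

Let \(\zeta\) be a primitive \(p^r\)th root of unity. The group of
\emph{cyclotomic units} of \(\QQ(\mu_{p^r})\) is generated by \(\pm\zeta\) and
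the quotients \((1-\zeta^a)/(1-\zeta)\) with \(p\nmid a\).

\begin{theorem}[Generation by cyclotomic symbols]\label{thm:main}
Let \(p\) be an odd prime and let \(r\geq1\). The Steinberg symbols of pairs
of cyclotomic units of \(\QQ(\mu_{p^r})\) generate
\[
 \bigl(K_2(\ZZ[\mu_{p^r}])\otimes\ZZ_p\bigr)^+ .
\]
They generate the whole of \(K_2(\ZZ[\mu_{p^r}])\otimes\ZZ_p\) if and only if
\(p\) satisfies Vandiver's conjecture. In particular, the McCallum--Sharifi
conjecture holds.
\end{theorem}

\begin{proof}
Inverting \(p\) enlarges \(K_2(\ZZ[\mu_{p^r}])\) by \(\FF_p^*\), so it does not
change the \(p\)-part. For \(p\nmid a\) we have
\(a\{\zeta,1-\zeta^a\}=0\). Hence the symbol of a root of unity and a
cyclotomic unit vanishes after tensoring with \(\ZZ_p\). Conjugation changes a
cyclotomic unit by a root of unity, so all the symbols in question lie in the
plus part.

Put \(Y_r:=K_2(\ZZ[\mu_{p^r},1/p])/p\), and let \(S_r\subseteq Y_r^+\) be the
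span of these symbols. By Nakayama's lemma, the first assertion is equivalent
to \(S_r=Y_r^+\).

Suppose first that \(r=1\), and take \(N=p\). The decomposition group at \(p\)
is \(\Delta\), and \(\chi\omega^{-1}\) is odd for every even \(\chi\). So the
local hypothesis of Theorem~\ref{thm:general} always holds. By that theorem
and Lemma~\ref{lem:half}, the closed sums span \(Y_1^+\). By
\eqref{eq:closed-units}, the space \(Y_1^+\) is thus spanned by symbols
\(\{\eta,\eta'\}\) in which both entries have the form
\((1-\alpha)/(1-\beta)\) with \(\alpha,\beta\in\mu_p\setminus\{1\}\). In
particular, \(S_1=Y_1^+\).

Now let \(r>1\). Put \(\Gamma=\Gal(\QQ(\mu_{p^r})/\QQ(\mu_p))\), and let
\(A_r\) be the \(p\)-part of the class group of \(\QQ(\mu_{p^r})\). By
Proposition~\ref{prop:tate}, \(Y_r\cong\mu_p\otimes A_r\). By (K2) and
\eqref{eq:delta}, the transfer \(Y_r\to Y_1\) corresponds to the norm
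\(A_r\to A_1\). Exactly one prime ramifies in the cyclotomic tower, and it is
totally ramified. Therefore the norm identifies the coinvariants
\((A_r)_\Gamma\) with \(A_1\) \cite[Proposition~13.22]{Washington}, and
\begin{equation}\label{eq:coinvariants}
 Y_r/I_\Gamma Y_r\xrightarrow{\ \sim\ }Y_1 ,
\end{equation}
where \(I_\Gamma\) is the augmentation ideal of \(\FF_p[\Gamma]\).

The norm of \(1-\zeta^a\) is \(1-\zeta^{ap^{r-1}}\) for \(p\nmid a\). Hence each
\(\eta\) above is the norm of a cyclotomic unit \(\widetilde\eta\) of
\(\QQ(\mu_{p^r})\). By (K1), the transfer of \(\{\widetilde\eta,\eta'\}\) is
\(\{\eta,\eta'\}\). So \(S_r\) maps onto \(Y_1^+\), and \eqref{eq:coinvariants}
gives
\[
 Y_r^+=S_r+I_\Gamma Y_r^+ .
\]
Since \(S_r\) is \(\Gamma\)-stable and \(I_\Gamma\) is nilpotent,
\(S_r=Y_r^+\).

Finally, \eqref{eq:coinvariants} shows that \(Y_r^-=0\) if and only if
\(Y_1^-=0\). The latter group is \(\mu_p\otimes A^+\).
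\end{proof}

In particular, the pairing \eqref{eq:pairing} is nonzero for every irregular
prime. We record two further consequences.

\begin{corollary}\label{cor:varpi}
For \(p\geq5\), the map
\[
 \varpi:H_1(X_1(p),\ZZ_p)\longrightarrow
 \bigl(K_2(\ZZ[\mu_p])\otimes\ZZ_p\bigr)^+
\]
of Busuioc and Sharifi is surjective.
\end{corollary}

\begin{proof}
The map \(\varpi\) is the restriction of a map on homology relative to cusps
\cite{Busuioc,Sharifi2011,SV}. That map sends the Manin symbol \([a:b]\), for
\(a,b\in\FF_p^*\), to \(\sym{\zeta^a}{\zeta^b}\). This Manin symbol is a path
with boundary \(\pm(c_b-c_a)\), where the cusp \(c_a\) depends only on \(a\).
Every closed sum is therefore the image of a closed path. The closed sums
generate the target by the proof of Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:products}
Let \(k\geq p+3\) be even. Then \(K_{2k-2}(\ZZ)\otimes\ZZ_p\) is generated by
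the products \(K_{2i-1}(\ZZ)\cdot K_{2j-1}(\ZZ)\), where \(i,j\geq3\) are odd
and \(i+j=k\).
\end{corollary}

\begin{proof}
Write \(H^m(-)\) for the \'etale cohomology of \(\ZZ[1/p]\). The
Quillen--Lichtenbaum theorem gives
\[
 K_{2i-1}(\ZZ)\otimes\ZZ_p\cong H^1(\ZZ_p(i)),\qquad
 K_{2k-2}(\ZZ)\otimes\ZZ_p\cong H^2(\ZZ_p(k)),
\]
with products corresponding to cup products up to sign; see
\cite[Chapter~VI]{Weibel} and \cite{DF}. Since \(H^3\) vanishes,
\[
 H^2(\ZZ_p(k))/p=H^2(\FF_p(k))\cong Y_1^{\omega^{2-k}} .
\]
For odd \(i\), let \(\eta_i\in H^1(\FF_p(i))\) be the class given by the
\(\omega^{1-i}\)-component of \(1-\zeta\), with \(\zeta\) of order \(p\). By
Theorem~\ref{thm:main}, the products \(\eta_i\cup\eta_{k-i}\) span
\(H^2(\FF_p(k))\) as \(i\) runs over the odd residues modulo \(p-1\). We may
take \(i=3,5,\ldots,p\), and then \(k-i\geq3\). Up to a nonzero scalar, each
\(\eta_i\) is the reduction of Soul\'e's cyclotomic element in
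\(H^1(\ZZ_p(i))\) \cite{Soule}. Nakayama's lemma finishes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

The proof evaluates one element, \(\Theta_\ell(\alpha,\beta)\), in two ways.
Pole exchange places its plus part in the span of the cyclotomic symbols of
the base level. Hilbert's Theorem~90 divides it by \(p\) in \(K_2(F)\) and so
reveals its ideal class. Letting \(\ell\) vary then yields generation.

We have not proved Sharifi's conjecture that \(\varpi\) and \(\Upsilon\) are
mutually inverse. Corollary~\ref{cor:varpi} is only the surjectivity that it
predicts. Theorems~\ref{thm:chain} and~\ref{thm:formula} do give explicit
homology classes with known images under \(\varpi\), and it would be
interesting to recover these classes directly from \(\Upsilon\).

Two questions also remain at a general level. The first is whether every even
character modulo \(N\) is a product of two good ones. By
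Theorem~\ref{thm:general}, this condition cannot be avoided when \(Y^\chi\) is
nonzero. The second is to treat primes dividing \(\varphi(N)\) when \(N\) is
not a power of \(p\). Sections~\ref{sec:exchange} and~\ref{sec:weighted} apply
to that case unchanged, but the eigenspace argument of
Section~\ref{sec:general} does not.

\end{document}
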